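\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\bG}{\mathbf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\check{\mathbb L}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
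\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nil}{\mathrm{nil}\text{-}}
\newcommand{\rmod}{\mathrm{mod}\text{-}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}

\title[Koszul duality for $B_{n-1}$-orbits]{Koszul duality for $B_{n-1}$-orbits on the flag variety and for Gan--Gross--Prasad models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_n=GL(n)$ or $SO(n)$, and let $B_{n-1}$ be a Borel subgroup of $G_{n-1}$. We show that the category of $(\fg_n,B_{n-1})$-modules with trivial infinitesimal character is Koszul. Its dual is a category of perverse sheaves on a cone of matrices whose strata are indexed by rook placements. More generally, we prove both halves of the Koszul duality conjecture of Finkelberg, Ginzburg and Travkin for all Rankin--Selberg models of $GL(n)\times GL(m)$ with $m<n$, and for all orthogonal Bessel models. The proof rests on a uniqueness theorem for categories with wall-crossing functors, whose hypotheses can be checked in codimension one.
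\end{abstract}

\maketitle

\section{Introduction}

Let $G_n$ be the complex group $GL(n)$ or $SO(n)$, with Lie algebra $\fg_n$ and flag variety $\B_n$. A Borel subgroup $B_{n-1}$ of $G_{n-1}$ has finitely many orbits on $\B_n$. Colarusso and Evens \cite{CE1,CE2} counted these orbits and determined their closure order, following work of Hashimoto and Magyar in the general linear case. They proposed as the next problem the structure of the category of $(\fg_n,B_{n-1})$-modules. In this paper we determine that category for the trivial infinitesimal character.

The answer belongs to the relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}, which attaches to a suitable spherical variety a Hamiltonian variety $M$ for the dual group. Finkelberg, Ginzburg and Travkin \cite{FGT} conjectured that the Borel equivariant category on either side is Koszul dual to the Borel monodromic category on the other. We follow the formulation in \cite[Conjecture 1.2.1 and \S1.5]{BFT}. When the spherical variety is a group, this is the Koszul duality of \cite{So,BGS,BY}. Braverman, Finkelberg and Travkin \cite{BFT} recently obtained a $\Z/2$-graded form of the conjecture, assuming the local conjecture of \cite{BZSV} with loop rotation. The graded conjecture is left open there. We prove it, with no such assumption, for the Gan--Gross--Prasad models \cite{GGP} listed in the abstract.

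In more detail, let $m<n$, with $n-m$ odd in the orthogonal case. The model is a subgroup $H\subset G_n\times G_m$ with a character $\psi$ of its Lie algebra. For $m=n-1$, it is the diagonal $G_{n-1}$ with $\psi=0$. Let $\cC_0$ be the category of coherent $(H,\psi)$-equivariant $D$-modules on $\B=\B_n\times\B_m$, and let $\cC\supset\cC_0$ be its unipotently monodromic version. For $m=n-1$, the category $\cC_0$ is that of finitely generated $(\fg_n,B_{n-1})$-modules with trivial infinitesimal character.

The dual variety $M$ is a symplectic vector space. It is $T^*(\C^n\otimes\C^m)$ in the general linear case, and the tensor product of a symplectic and an orthogonal space in the orthogonal case. Let $\W$ be its Weyl algebra, and let $\check B$ be a Borel subgroup of the dual group. Let $\check\cC$ be the category of finite length $\W$-modules whose composition factors are $\check B$-equivariant. Write $\mathbb L$ and $\LL$ for the direct sums of the simple objects of $\cC$ and $\check\cC$, and put
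\[
A=\Ext^\bullet_{H,\psi}(\mathbb L,\mathbb L),\qquad E=\Ext^\bullet_{\check B}(\LL,\LL),\qquad \bar E=\Ext^\bullet_{\W}(\LL,\LL).
\]
The first two are computed in equivariant derived categories. For a graded algebra, ``mod'' denotes the ungraded finite dimensional right modules, and ``nil'' denotes those killed by all components of large degree.

\begin{thm}\label{t:main}
In both the general linear and the orthogonal case:
\begin{enumerate}
\item There are equivalences $\cC\simeq\nil E$ and $\cC_0\simeq\rmod\bar E$.
\item There is an equivalence $\check\cC\simeq\nil A$.
\item The algebras $\bar E$ and $A$ are Koszul, and they are Koszul dual to each other.
\end{enumerate}
\end{thm}

Parts (1) and (2) are the two assertions of the conjecture, in the form of \cite{So,BGS}. Corollary \ref{c:derived} gives the form for derived categories. The algebra $E$ is concrete. It is the equivariant extension algebra of the intersection complexes on a cone $\I$ of matrices, and it also has a purely algebraic description by pairs of lattices (Remark \ref{r:model}). We do not prove the conjecture for other spherical varieties. We prove compatibility with the Hecke actions on isomorphism classes of objects, and not as an equivalence of module categories.

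We follow Soergel's strategy \cite{So} of embedding both sides in one algebraic category. The reduction to codimension one goes back to \cite{AJS}, and it was used for real groups in \cite{BV}. The relation between the weights of $M$ and the orbits of codimension one is due to Sakellaridis \cite{Sa}. In the general linear case, part (1) has a close precedent in Webster's description of Gelfand--Tsetlin modules by extension algebras \cite{We}. That description uses a polarization of $M$ stable under the dual group, which does not exist in general in the orthogonal case. Our main device is to record the intersection form of an object against a single object of rank one. We show that this form determines the object, and that wall-crossing acts on it by extension of scalars.

Section \ref{s:prelim} fixes the groups and categories, and Section \ref{s:orbits} studies the orbits on the two sides. Section \ref{s:unique} contains the uniqueness theorem. Its hypotheses are verified for projective modules in Section \ref{s:proj} and for intersection complexes in Section \ref{s:ic}. We prove Theorem \ref{t:main} in Section \ref{s:koszul}, and we give examples in low rank in Section \ref{s:ex}.

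\section{Preliminaries}\label{s:prelim}

\subsection{The subgroup $H$}
We assume $m\ge1$ in the general linear case and $m\geq2$ in the orthogonal case; otherwise $M=0$. Write $\C^{m+1}=\C^m\oplus\C e$, and let $K=G_m\subset G_{m+1}$ fix $e$. Let $LU\subset G_n$ be the parabolic subgroup with Levi factor $L=G_{m+1}\times GL(1)^k$ that stabilizes a flag of dimensions $m+1,m+2,\dots,n$ (resp.\ an isotropic flag of dimensions $1,\dots,k$).

If $k>0$, then $\fu$ is generated by an $L$-submodule $\fu_1$, which is the sum of $\C^{m+1}$ and $k-1$ root spaces. The torus $GL(1)^k$ acts on these summands by distinct characters. Let $\psi$ be a character of $\fu$ that is nonzero on each of these root spaces and has kernel $\C^m$ on $\C^{m+1}$. Put $H=K\ltimes U$, and extend $\psi$ by zero on the Lie algebra of $K$. We embed $H$ in $G_n\times K$ by the inclusion and the projection.

Let $\bG=GL(n)\times GL(m)$ in the general linear case. In the orthogonal case, let $\bG$ be the quotient of $Spin(n)\times Spin(m)$ by the diagonal $\Z/2$. Then $H\subset\bG$, and $\B$ is the flag variety of $\bG$. Let $\ft$, $W$ and $\rho$ be the abstract Cartan algebra, the Weyl group and the half sum of positive roots. A weight $\nu$ of $\bG$ gives a line bundle $\cL^\nu$, with $\cL^{2\rho}$ anticanonical. Let $\U$ be the enveloping algebra of $\bG$ and $Z$ its centre. Put
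\[
S=\C[\ft^*],\qquad R=\C[[\ft^*]],
\]
and let $\fm$ be the maximal ideal of $R$.

An \emph{$(H,\psi)$-module} is a $\U$-module $X$ on which $h\mapsto h-\psi(h)$ integrates to an algebraic action of $H$. The pair $(\fu,\psi)$ comes from an even good grading. Hence Skryabin's theorem (see \cite[\S6]{GG} and \cite{BGo}) and the reductivity of $K$ give
\begin{equation}\label{e:skr}
H^i(H,F\otimes X)=0\quad\text{for $i>0$ and every finite dimensional $H$-module $F$.}
\end{equation}
By localization \cite{BB}, the category $\cC_0$ (resp.\ $\cC$) consists of the finitely generated $(H,\psi)$-modules with trivial (resp.\ generalized trivial) infinitesimal character.

For $m=n-1$, equivariance under $K$ on $\B$ is the same as equivariance under $B_{n-1}$ on $\B_n$. In this case $\cC$ is also the category of finitely generated $\fg_n$-modules with generalized trivial infinitesimal character on which $\fb_{n-1}$ acts locally finitely with integral generalized weights.

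\subsection{The dual side}\label{ss:dual}
We regard elements of $\ft$ as linear forms on $\ft^*$, the Lie algebra of the dual torus $\check T$.

In the general linear case, let $x_1,\dots,x_n,z_1,\dots,z_m$ be the standard basis of $\ft$. Put
\[
\Xi=\{\pm(x_a+z_b)\},\qquad N=\I=\C^n\otimes\C^m,\qquad \sB=\check B.
\]
Here $\W=D(N)$, with the usual action of $GL(n)\times GL(m)$.

In the orthogonal case, write $\{n,m\}=\{2r+1,2r'\}$, and let $x_1,\dots,x_r,z_1,\dots,z_{r'}$ be the standard basis of $\ft$. The dual group is $Sp(V)\times SO(V')$ with $\dim V=2r$ and $\dim V'=2r'$, and $M=V\otimes V'$. Let $V'_+\subset V'$ be the Lagrangian with weights $z_b$. Put
\[
\Xi=\{\pm x_a\pm z_b\},\qquad N=\Hom(V'_+,V),\qquad \I=\{\phi\in N:\phi(V_+')\text{ is isotropic}\}.
\]
Then $\W=D(N)$. Let $\sB=\check B\cap(Sp(V)\times GL(V'_+))$. The action of this Levi subgroup on $\W$ is the geometric one, up to an integral character. The remaining part $\Lambda^2V'_+$ of the Lie algebra of $\check B$ acts by the quadratic equations of $\I$.

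So in both cases the $\check B$-equivariant $\W$-modules are the $\sB$-equivariant $D$-modules on $N$ supported on $\I$. By Lemma \ref{l:cone} below, the coherent ones are regular holonomic. We identify the $\check B$-equivariant derived category with $D^b_\sB(\I)$, which is a full subcategory of $D^b_{\check T}(N)$.

The set $\Xi$ consists of the weights of $M$. No $\mu\in\Xi$ is proportional to a coroot of $\bG$, and all the lines $\C\mu$ are conjugate under $W$. The weights of $N$ are primitive and pairwise nonproportional.

\begin{dfn}
A \emph{chamber} is a set $c=\{\mu\in\Xi:\mu(y)>0\}$, where $y\in\ft^*$ is real and dominant and no $\mu\in\Xi$ vanishes at $y$. A \emph{rook placement} is a set of lines $\C\mu$, $\mu\in\Xi$, no two of which involve the same $x_a$ or the same $z_b$.
\end{dfn}

The number of rook placements is
\[
p=\sum_j j!\binom nj\binom mj,\qquad\text{resp.}\qquad p=\sum_j2^jj!\binom rj\binom{r'}j.
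\]
For $m=n-1$, these are the orbit counts of \cite[Section 3.3]{CE2}.

Let $c_0$ be the chamber that contains no weight of $N$. In the orthogonal case, let $t$ be the change of sign of $z_{r'}$. If $r'\ge2$, let $s'$ be the reflection in $z_{r'-1}+z_{r'}$, and put $c_{s'}=tc_0$. For every other simple reflection $s$, put $c_s=c_0$. Each $c_s$ is defined by a point $y$ whose stabilizer in $W$ is $\{1,s\}$.

\section{Orbits and rook placements}\label{s:orbits}

\subsection{$H$-orbits on $\B$}
An orbit $Y=Hy$ is \emph{relevant} if $\psi$ vanishes on $\fh_y$. Let $\ft_Y\subset\ft$ be the image of $\fh_y$ in $\fb_y/[\fb_y,\fb_y]=\ft$. It is a rational subspace, and its dimension is the rank of $H_y$.

\begin{lem}\label{l:orbits}
The group $H$ has finitely many orbits on $\B$, and it acts freely on the open orbit $Y_0$. Moreover:
\begin{enumerate}
\item $Y_0$ is the only relevant orbit with $\ft_Y=0$.
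\item If $Y$ is relevant and $\dim\ft_Y=1$, then $\ft_Y=\C\mu$ with $\mu\in\Xi$, and this line determines $Y$.
\item There are at least $p$ relevant orbits.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof we allow all $m\ge0$. Suppose first that $n=m+1$. Finiteness is known \cite{CE2}. By Sections 2.3 and 6.2 of \emph{loc.\ cit.}, the open $K$-orbit on $\B_{m+1}$ consists of the flags $F_\bullet$ with $F_1\not\subset\C^m$ and, in the general linear case, $e\notin F_m$. Its stabilizer is a Borel subgroup of $G_{m-1}$. So the $K$-orbits on $\B$ that lie over it correspond to the $G_{m-1}$-orbits on $\B_m\times\B_{m-1}$, with the same stabilizers.

If instead $F_1\subset\C^m$, let $P'\subset K$ be the stabilizer of $F_1$. The elements of $P'$ acting trivially on $\C^{m+1}/F_1$ (resp.\ $F_1^\perp/F_1$) fix $F_\bullet$, and they form a normal subgroup of positive rank. Each point of $\B_m$ is fixed by a maximal torus of $P'$, and this torus meets the subgroup in a nontrivial torus. The case $e\in F_m$ is dual. Freeness and (1) now follow by induction on $m$.

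Let $n$ be arbitrary. Every $U$-orbit on $\B$ contains a point $y$ fixed by $GL(1)^k$. These points form finitely many copies of $\B_{m+1}\times\B_m$, so there are finitely many $H$-orbits. Suppose that such a point $y$ is relevant and that $H_y$ has rank zero. Then $y$ lies in the open $K$-orbit of its copy. Hence no line in $\C^{m+1}$ that is stable under $B_y\cap L$ lies in $\C^m$. Relevance now forces $\fb_y\cap\fu_1=0$. So $\fb_y$ contains the opposite space $\fu_{-1}$, and $y$ lies in the open $LU$-orbit, where $U$ acts freely. This proves freeness and (1).

For (2), conjugate $y$ so that a maximal torus of $H_y$ is the image of a primitive cocharacter $\tau$ of $K$. Up to isogeny, the centralizers of $\tau$ are
\[
H^\tau=\prod_iGL(a_i)\times H',\qquad \bG^\tau=\prod_i\bigl(GL(a_i)\times GL(a_i)\bigr)\times\bG',
\]
where $(\bG',H')$ is a smaller pair of the same kind. The components of $\B^\tau$ are flag varieties of $\bG^\tau$, and they are indexed by the image $\mu\in W\tau$ of $\tau$ in $\ft$. Two flags in $\C^{a_i}$ are fixed by a common maximal torus. Since $H_y$ has rank one, we get $\sum a_i=1$, and so $\mu\in\Xi$. By (1) for $H'$, the point $y$ lies in the open $H^\tau$-orbit of its component. The element $\mu$ determines the $K$-conjugacy class of $\tau$ and the component, so it determines $Y$.

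For (3), let $T_j\subset K$ be the torus formed by the first $j$ diagonal coordinates. Then $H^{T_j}=T_j\times H'$. A generic point $y$ of a component of $\B^{T_j}$ satisfies $(H_y)^{T_j}=T_j$, so $T_j$ is a maximal torus of $H_y$. The point is relevant, because $\psi$ vanishes on $\mathrm{Lie}\,T_j$ and on all nonzero weight spaces of $T_j$. As the component varies, $\ft_Y$ runs through the $W$-conjugates of $\mathrm{Lie}\,T_j$. These are the spans of the placements with $j$ rooks, and distinct placements have distinct spans.
\end{proof}

\begin{lem}\label{l:slice}
There is a relevant orbit $D$ of codimension one with the following properties.
\begin{enumerate}
\item The open set $Y_0\cup D$ is isomorphic to $H\times^{\mathbb G_m}\mathbb A^1$, where $\mathbb G_m$ acts with weight one.
\item There is $\mu_D\in\Xi$ such that $\ft_D=\C\mu_D$, and the $H$-invariant rational section of $\cL^\nu$ has order $\mu_D(\nu)$ along $D$ for every $\nu$.
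\item There is a real $W$-invariant $\zeta\in\ft^*$ with $\mu_D(\rho+\zeta)=\frac12$.
\end{enumerate}
\end{lem}

\begin{proof}
The open $K$-orbit on $\B_{m+1}\times\B_m$ is affine, so its complement contains an orbit of codimension one. The stabilizer of this orbit has dimension one, and it contains a torus by Lemma \ref{l:orbits}(1). Let $D=Hy$ be the corresponding orbit inside the open $LU$-orbit. It has the same stabilizer, so it is relevant.

The group $H_y^0=\mathbb G_m$ acts linearly on a big cell centred at $y$. Choose an eigenline $C$ transverse to $D$. It meets the free orbit, so $\mathbb G_m$ acts on it with weight $\pm1$. The map $H\times^{\mathbb G_m}C\to Y_0\cup D$ is \'etale, surjective and birational, hence an isomorphism. This proves (1). An invariant section of $\cL^\nu$ restricts to a power of the coordinate on $C$, which gives (2).

In the orthogonal case $H$ is unimodular. The wedge product of a basis of $\fh$ is then an invariant section of $\cL^{2\rho}$, and by (1) it vanishes to order one along $D$. So we take $\zeta=0$. In the general linear case $\mu_D$ is nonzero on the $W$-invariants, so $\zeta$ exists.
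\end{proof}

\subsection{$\sB$-orbits on $\I$}
\begin{lem}\label{l:cone}
The group $\sB$ has at most $p$ orbits on $\I$, and all stabilizers are connected.
\end{lem}

\begin{proof}
View a point of $\I$ as a matrix. Column operations make its nonzero columns linearly independent. They then define a flag, which is isotropic in the orthogonal case. By the Bruhat decomposition, we may move these columns to standard basis vectors. The nonzero entries of the resulting matrix form a rook placement.

Each rook gives a canonical isomorphism between a graded piece of the standard flag in the source and one in the target. Therefore the image of the stabilizer in $\check T$ is the common kernel of the characters in the placement. This is a torus, and the kernel of the map to $\check T$ is unipotent.
\end{proof}

Thus the simple objects of $\check\cC$ are the intersection complexes $IC_\sigma$ of the orbits $\sigma\subset\I$, with constant coefficients.

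\section{A uniqueness theorem}\label{s:unique}

For an $R$-linear category $\E$ and a prime $\fp$ of $R$, let $\E_\fp$ be the category obtained by localizing all morphism spaces. For $\mu\in\Xi$, let $\mathcal J_\mu$ be the additive $R_{(\mu)}$-linear category generated by two objects $J_\mu$ and $J_{-\mu}$ such that all four morphism spaces are free of rank one, and both composites of generators $J_\mu\rightleftarrows J_{-\mu}$ equal $\mu$.

\begin{dfn}\label{d:wall}
A \emph{wall-crossing category} is an idempotent complete additive $R$-linear category $\E$ with the following data. For each chamber $c$ there is an object $Q_c$. For each simple reflection $s$ there are an additive $R^s$-linear category $\E^s$ and an $R^s$-linear biadjoint pair $\pi_s^*:\E^s\to\E$, $\pi_{s*}:\E\to\E^s$. We put $\theta_s=\pi_s^*\pi_{s*}$, and we require:
\begin{enumerate}
\item[(W1)] The morphism spaces of $\E$ are free of finite rank over $R$. Every object is a summand of a direct sum of objects $\theta_{s_1}\cdots\theta_{s_l}Q_c$.
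\item[(W2)] The natural map $R\otimes_{R^s}\Hom(X,X')\to\Hom(\pi_s^*X,\pi_s^*X')$ is bijective, and $Q_{c_s}\cong\pi_s^*Q^s$ for some object $Q^s$.
\item[(W3)] Let $\fp$ be a prime of height one. If $\fp=(\mu)$ with $\mu\in\Xi$, there is a full embedding $\E_\fp\to\mathcal J_\mu$ that sends $Q_c$ to $J_{\mu}$ if $\mu\in c$, and to $J_{-\mu}$ otherwise. If $\fp$ is not of this form, there is a full embedding of $\E_\fp$ in the free $R_\fp$-modules of finite rank that sends every $Q_c$ to a module of rank one.
\end{enumerate}
\end{dfn}

\begin{thm}\label{t:unique}
Any two wall-crossing categories are $R$-linearly equivalent, by an equivalence that matches the objects $\theta_{s_1}\cdots\theta_{s_l}Q_c$.
\end{thm}

Let $\mathcal Z$ be the category of pairs $(V_0\subset V_1)$ of free $R$-modules of the same finite rank. A morphism is a map of the larger modules that preserves the smaller ones. By (W1) and (W3), we have $\End(Q_c)=R$. So composition of morphisms defines a map
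\[
\V_c(P)=\bigl(\Hom(Q_c,P)\longrightarrow\Hom_R(\Hom(P,Q_c),R)\bigr),
\]
which is functorial in $P\in\E$.

\begin{lem}\label{l:ff}
The functor $\V_c$ is a full embedding $\E\to\mathcal Z$. Moreover $\V_c(Q_{c'})\cong(R\subset f^{-1}R)$, where $f$ is the product of the $\mu\in c\setminus c'$.
\end{lem}

\begin{proof}
Localize at a prime $\fp$ of height one. If $\fp=(\mu)$ with $\mu\in c$, then
\[
\V_c(J_\mu)=(R_\fp\subset R_\fp),\qquad\V_c(J_{-\mu})=(R_\fp\subset\mu^{-1}R_\fp).
\]
The generators $J_\mu\to J_{-\mu}$ and $J_{-\mu}\to J_\mu$ go to $1$ and $\mu$. These generate the morphisms between the two pairs. At any other prime, every object is a sum of copies of $Q_c$.

Hence $\V_c$ takes values in $\mathcal Z$, and it is bijective on morphisms at every prime of height one. The morphism spaces of $\E$ and of $\mathcal Z$ are reflexive, so it is bijective on morphisms. The same local computation gives the last assertion.
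\end{proof}

\begin{lem}\label{l:theta}
For $c=c_s$ and $P\in\E$, we have $\V_c(\theta_sP)\cong R\otimes_{R^s}\V_c(P)$, where $R$ acts on the first factor.
\end{lem}

\begin{proof}
Write $Q=Q_c=\pi_s^*Q^s$. By (W2), we have $\End(Q^s)=R^s$. Define $\V^s(X)$ for $X\in\E^s$ as above, using $Q^s$ and $R^s$. Then (W2) gives $\V_c(\pi_s^*X)\cong R\otimes_{R^s}\V^s(X)$. It remains to identify $\V^s(\pi_{s*}P)$ with $\V_c(P)$ over $R^s$.

The two adjunctions give
\[
\Hom(Q^s,\pi_{s*}P)=\Hom(Q,P),\qquad\Hom(\pi_{s*}P,Q^s)=\Hom(P,Q).
\]
Under these identifications, composition in $\E^s$ is $(f,g)\mapsto\tr(gf)$. Here $\tr:R\to R^s$ sends $a\in\End(Q)$ to the composite of the unit, $\pi_{s*}(a)$, and the counit.

By (W2) and Yoneda's lemma, $\pi_{s*}Q\cong Q^s\oplus Q^s$. So the pairing is perfect for $P=Q$; that is, $(a,b)\mapsto\tr(ab)$ is a perfect pairing on $R$. Therefore composition with $\tr$ identifies the $R$-dual of any $R$-module with its $R^s$-dual. Applying this to $\Hom(P,Q)$ completes the proof.
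\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Let $\E$ and $\E'$ be wall-crossing categories. Say that $P\in\E$ and $P'\in\E'$ \emph{correspond} if $\V_c(P)\cong\V_c(P')$.

This does not depend on $c$. Indeed, $\V_{c'}(P)$ is built from the morphisms between $Q_{c'}$ and $P$ and their compositions. By Lemma \ref{l:ff}, these can be computed in $\mathcal Z$ from $\V_c(P)$ and the pair $(R\subset f^{-1}R)$.

The two objects $Q_c$ correspond. By Lemma \ref{l:theta}, if $P$ and $P'$ correspond, then so do $\theta_sP$ and $\theta_sP'$. By (W1), the full embeddings $\V_{c_0}$ of $\E$ and $\E'$ have the same essential image.
\end{proof}

\begin{rem}\label{r:model}
The proof constructs the category by linear algebra. One starts from the pairs $(R\subset f^{-1}R)$, applies the operations $R\otimes_{R^s}-$, and takes summands. For the one reflection $s'$, one first passes from $\V_{c_0}$ to $\V_{tc_0}$.
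\end{rem}

\section{Projective modules}\label{s:proj}

\subsection{Deformation and translation}
Let $\mathcal X$ be the set of sums of $\rho$ and a weight of $\bG$. Let $\xi\in\ft^*\otimes R$ be the tautological point. For $\lambda\in\mathcal X$, let $\D_{\lambda+\xi}$ be the sheaf of twisted differential operators on $\B$ with coefficients in $R$ and parameter $\lambda+\xi$. Modulo $\fm$, it acts on $\cL^{\lambda-\rho}$. Its ring of global sections is $\U\otimes_ZR$, where $Z$ acts by evaluation at $\lambda+\xi$.

Let $\hat\cC_\lambda$ be the category of finitely generated $(H,\psi)$-modules over $\U\otimes_ZR^{W_\lambda}$, and write $\hat\cC=\hat\cC_\rho$. Then $\cC_0$ (resp.\ $\cC$) consists of the objects of $\hat\cC$ killed by $\fm$ (resp.\ by a power of $\fm$). We use the following standard facts \cite{BB,BGi,BGe}.
\begin{enumerate}
\item[(T1)] The functor $\Gamma$ on $\D_{\lambda+\xi}$-modules is exact for dominant $\lambda$, and it is an equivalence for $\lambda=\rho$. After localization at a prime containing no coroot, it is an equivalence for every $\lambda$.
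\item[(T2)] For dominant $\lambda$, the translation functors $T_\rho^\lambda$ and $T_\lambda^\rho$ are biadjoint, and $T_\rho^\lambda\Gamma(\mathcal M)=\Gamma(\cL^{\lambda-\rho}\otimes\mathcal M)$. Consequently $T_\rho^\lambda T_\lambda^\rho X\cong R\otimes_{R^{W_\lambda}}X$.
\item[(T3)] Every projective endofunctor of the modules with generalized trivial infinitesimal character is a direct sum of summands of products of wall-crossing functors.
\end{enumerate}
We identify $\hat\cC$ with a category of $\D_{\rho+\xi}$-modules.

For dominant $\lambda\in\mathcal X$, put $c(\lambda)=\{\mu\in\Xi:\mu(\lambda+\zeta)>0\}$. By Lemma \ref{l:slice}, every $\mu(\lambda+\zeta)$ lies in $\frac12+\Z$, so $c(\lambda)$ is a chamber. Every chamber has this form.

For each simple $s$, choose a dominant $\lambda_s\in\mathcal X$ with stabilizer $\{1,s\}$ and $c(\lambda_s)=c_s$. In the orthogonal case, take the $x_a(\lambda_s)$ integral and the $z_b(\lambda_s)$ half-integral; this is the reason for the spin cover. Let $\E$ and $\E^s$ be the categories of projective objects in $\hat\cC$ and $\hat\cC_{\lambda_s}$. Put $\pi_s^*=T_{\lambda_s}^\rho$ and $\pi_{s*}=T^{\lambda_s}_\rho$.

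For a finite dimensional $H$-module $F$ and a dominant $\lambda\in\mathcal X$, define
\[
P_F=\D_{\rho+\xi}\otimes_{\fh}(F\otimes\psi),\qquad Q_\lambda=\cL^{\rho-\lambda}\otimes\bigl(\D_{\lambda+\xi}\otimes_\fh\psi\bigr).
\]
They represent the functors $X\mapsto(F^*\otimes X)^H$ and $X\mapsto(T_\rho^\lambda X)^H$. By \eqref{e:skr} they are projective, and the $P_F$ generate $\hat\cC$. By adjunction, $Q_\lambda$ is the image under $T_\lambda^\rho$ of the projective object of $\hat\cC_\lambda$ that represents $H$-invariants.

\begin{lem}\label{l:flat}
The complex $\D_{\rho+\xi}\otimes\Lambda^\bullet\fh\otimes F\otimes\psi$ is a resolution of $P_F$, and it remains one after any base change of $R$. In particular $P_F$ is flat over $R$.
\end{lem}

\begin{proof}
The zero fibre of the moment map $T^*\B\to\fh^*$ is the union of the conormal bundles of the orbits. By Lemma \ref{l:orbits}, it has codimension $\dim\B=\dim H$. So the components of the moment map form a regular sequence. For the order filtration, the associated graded of our complex is their Koszul complex, tensored with $F$ and the coefficient ring.
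\end{proof}

\subsection{Localization in codimension one}
\begin{lem}\label{l:local}
Let $\fp\subset R$ be a prime of height at most one.
\begin{enumerate}
\item If $\fp$ contains no $\mu\in\Xi$, then restriction to $Y_0$ embeds $\E_\fp$ fully in the free $R_\fp$-modules, and each $Q_\lambda$ has rank one.
\item If $\fp=(\mu)$ with $\mu\in\Xi$, then $\E_\fp$ embeds fully in $\mathcal J_\mu$. The object $Q_\lambda$ goes to $J_\mu$ if $\mu\in c(\lambda)$, and to $J_{-\mu}$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
We first note which orbits can carry a nonzero equivariant twisted $D$-module with coefficients in $R_\fp$. An irrelevant orbit cannot, because a unipotent element of the stabilizer would act algebraically with a nonzero eigenvalue. Suppose that $\ft_Y$ contains a rational element $\eta$ with $\eta(\xi)\notin\fp$. A corresponding semisimple element of the stabilizer acts on a fibre with rational eigenvalues, and also by $\eta(\xi)$ plus a rational number. Since $\eta(\xi)-q$ is a unit of $R_\fp$ for every rational $q$, the fibre vanishes. By Kashiwara's lemma, restriction to the complement of a closed union of such orbits is an equivalence.

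In case (1), Lemma \ref{l:orbits} shows that only $Y_0$ remains. Since $Y_0$ is free, the equivariant modules on it are just $R_\fp$-modules, and $Q_\lambda$ restricts to $R_\fp$.

In case (2), change the sign of $\mu$ if necessary, and choose $w\in W$ with $w\mu=\mu_D$. The parameters $\rho+\xi$ and $w\rho+w\xi$ define the same homomorphism $Z\to R_\fp$, and $\fp$ contains no coroot. By (T1), we may localize our modules with the second parameter.

The stabilizer in $W$ of the generic point of $\fp$ is trivial. So for either parameter, tensoring with a line bundle amounts to tensoring with a finite dimensional module and projecting to one infinitesimal character. This description does not involve $w$. Hence $Q_\lambda$ becomes
\[
\cL^{w\rho-w\lambda}\otimes\bigl(\D_{w\lambda+w\xi}\otimes_\fh\psi\bigr).
\]

By Lemma \ref{l:orbits}(2), only the orbits $Y_0$ and $D$ now remain. By Lemma \ref{l:slice}, restriction to the slice $\mathbb A^1$ is an equivalence onto the $R_\fp\langle u,\partial\rangle$-modules on which $u\partial-\mu$ is diagonalizable with integer eigenvalues. Here we write $\mu$ for $\mu(\xi)$.

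Let $X_j$ be the cyclic module with the relation $u\partial=j+\mu$. The $X_j$ are projective generators, and all morphism spaces between them are free of rank one. The elements $u$ and $\partial$ give generators $X_{j+1}\rightleftarrows X_j$, with composite $j+1+\mu$. This is a unit unless $j=-1$. So the finitely generated projectives form the category $\mathcal J_\mu$, with $J_\mu=X_0$ and $J_{-\mu}=X_{-1}$. Finally, Lemma \ref{l:slice} shows that $Q_\lambda$ restricts to $X_j$ with
\[
j=\mu_D(w\lambda-\rho)=\mu(\lambda+\zeta)-\tfrac12 .\qedhere
\]
\end{proof}

\begin{prop}\label{p:proj}
The object $Q_\lambda$ depends up to isomorphism only on $c(\lambda)$. With these objects, $\E$ is a wall-crossing category. It has at least $p$ indecomposable objects.
\end{prop}

\begin{proof}
Let $P,P'\in\E$. The functor $\Hom(P,-)$ is exact and commutes with direct sums, so $\Hom(P,P')$ is flat over $R$ by Lemma \ref{l:flat}. By Lemma \ref{l:local} for $\fp=0$, it therefore embeds in the finitely generated $R$-module $\Hom(P|_{Y_0},P'|_{Y_0})$. Hence it is free of finite rank.

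If $c(\lambda)=c(\lambda')$, then the composite of generators $Q_\lambda\rightleftarrows Q_{\lambda'}$ is a unit at every prime of height one. So $Q_\lambda\cong Q_{\lambda'}$. Now (W2) follows from (T2), and (W3) is Lemma \ref{l:local}.

Since $R$ is complete, $\E$ is a Krull--Schmidt category. Its indecomposable objects are the projective covers of the simple objects of $\cC_0$. Every relevant orbit carries a simple object, so there are at least $p$ of them.

To finish (W1), we show that each simple object $X$ receives a nonzero map from some $\theta_{s_1}\cdots\theta_{s_l}Q_\lambda$. We have $(F_0\otimes X)^H\neq0$ for some simple $H$-module $F_0$, and $F_0$ is a subquotient of a finite dimensional $\bG$-module $F$. By \eqref{e:skr}, $(F\otimes X)^H\ne0$. So $(\Phi X)^H\neq0$ for a projective functor $\Phi$ from $\rho$ to some dominant $\lambda\in\mathcal X$. By (T2), the functor $\Phi$ is a summand of $T_\rho^\lambda T_\lambda^\rho\Phi$. Applying (T3) to $T_\lambda^\rho\Phi$, we find a sequence of reflections with
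\[
0\neq(T_\rho^\lambda\theta_{s_l}\cdots\theta_{s_1}X)^H=\Hom(\theta_{s_1}\cdots\theta_{s_l}Q_\lambda,X).\qedhere
\]
\end{proof}

\section{Intersection complexes on $\I$}\label{s:ic}

Call an object of $D^b_\sB(\I)$ \emph{semisimple} if it is a direct sum of shifts of the $IC_\sigma$. We write $\Hom^\bullet$ for the graded morphisms in the equivariant category. They form finitely generated modules over $H^\bullet_{\check T}(\mathrm{pt})=S$.

Let $c$ be a chamber, defined by $y$, and let $N_c\subset N$ be the sum of the weight spaces with weights in $c$. It is $\sB$-stable because $y$ is dominant. It lies in $\I$. Indeed, in the orthogonal case the $b$-th column of $\phi\in N_c$ has $y$-weights greater than $z_b(y)$, and $z_b(y)+z_{b'}(y)\ge0$ for $b\neq b'$. Let $\delta_c$ be the constant perverse sheaf on $N_c$. Note that $N_{c_0}=0$.

For $s\neq s'$, the minimal parabolic $\mathsf P_s\supset\sB$ acts on $\I$. Let $\pi_s:\sB\backslash\I\to\mathsf P_s\backslash\I$ be the resulting $\mathbb P^1$-bundle. The functors $\pi_s^*$ and $\pi_{s*}$ are biadjoint up to shift, and they preserve semisimple complexes by the decomposition theorem \cite{BBD,BL}. The Leray--Hirsch theorem gives
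\begin{equation}\label{e:LH}
\Hom^\bullet(\pi_s^*X,\pi_s^*X')=S\otimes_{S^s}\Hom^\bullet(X,X').
\end{equation}
The sheaf $\delta_{c_0}$ lies in the image of $\pi_s^*$.

The reflection $s'$ does not preserve $N$. To treat it, lift $t$ to the element of $O(V')$ that exchanges the basis vectors of weights $\pm z_{r'}$. This element normalizes $\check B$, and it acts on $\W$ as the Fourier transform in the last column. So it defines an exact autoequivalence $t$ of $D^b_\sB(\I)$. This functor permutes the simple objects, is semilinear over $S$, and sends $\delta_{c_0}$ to $\delta_{tc_0}$. With $s=ts't$, we put $\pi_{s'}^*=t\pi_s^*$ and $\pi_{s'*}=\pi_{s*}t$. The properties above then hold for $s'$ as well.

Let $\check\E$ be the category whose objects are the direct sums of summands of the complexes $\theta_{s_1}\cdots\theta_{s_l}\delta_c$, with morphism spaces $\Hom^\bullet\otimes_SR$. Define $\check\E^s$ in the same way over $R^s$, from the summands of their images under $\pi_{s*}$.

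\begin{prop}\label{p:ic}
With the objects $\delta_c$, the category $\check\E$ is a wall-crossing category. Its indecomposable objects are the $IC_\sigma$ that it contains, and these are pairwise nonisomorphic.
\end{prop}

\begin{proof}
Morphisms between the $IC_\sigma$ have nonnegative degree, and those of degree zero are scalars. So their completed endomorphism rings are local, and distinct $IC_\sigma$ remain nonisomorphic. This proves the last assertion and idempotent completeness. Condition (W2) follows from \eqref{e:LH}.

We use Braden's theorem \cite{Br}. For a cocharacter $y$ of $\check T$, let $N^y\subset N^+\subset N$ be its fixed and attracting subspaces. Hyperbolic restriction is $!$-restriction to $N^+$ followed by $*$-restriction to $N^y$. It preserves purity, so it takes each $IC_\sigma$ to a semisimple $\check T$-equivariant complex.

Let $\F$ be semisimple. If $y$ defines the chamber $c$, then $N^y=0$ and $N^+=N_c$. By contraction, $\Hom^\bullet(\delta_c,\F)$ is the equivariant cohomology of the hyperbolic restriction of $\F$, up to shift. Hence it is free over $S$. The adjunctions are $S^W$-linear, so
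\[
\Hom^\bullet(\theta_{s_1}\cdots\theta_{s_l}\delta_c,\F)\cong\Hom^\bullet(\delta_c,\theta_{s_l}\cdots\theta_{s_1}\F)
\]
is free over $S^W$. It is thus a maximal Cohen--Macaulay graded $S$-module, and so it is free over $S$. This proves (W1).

For (W3), let $\fp$ have height one. If $\fp=(\mu)$ for a weight $\mu$ of $N$, choose $y$ so that $N^y$ is the line of weight $\mu$. Otherwise choose $y$ with $N^y=0$. Consider the part of $N$ where a coordinate of weight $\mu'$ is nonzero. There the class $\mu'$ acts by zero on every equivariant complex. Hence every complex extended, by $!$ or $*$, from a stable subset of $N\setminus N^y$ vanishes after localization at $\fp$. It follows that after localization $\F$ is isomorphic to its hyperbolic restriction.

If $N^y=0$, this is a sum of copies of $\delta_{c_0}$, and each $\delta_c$ gives one copy. Suppose that $N^y$ is the line of weight $\mu$. Since $\mu$ is primitive, the only simple equivariant perverse sheaves on this line are the constant sheaf and the skyscraper at $0$. The composite of the restriction and Gysin maps between them is the Euler class $\pm\mu$. So they generate $\mathcal J_\mu$. The object $\delta_c$ becomes the constant sheaf if $\mu\in c$, and the skyscraper otherwise.
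\end{proof}

\section{Koszul duality}\label{s:koszul}

\subsection{The first equivalence}
\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Theorem \ref{t:unique} and Propositions \ref{p:proj} and \ref{p:ic} give an equivalence $\E\simeq\check\E$. The first category has at least $p$ indecomposable objects. By Lemma \ref{l:cone}, the second has at most $p$. So both have exactly $p$, and \emph{every} $IC_\sigma$ lies in $\check\E$.

Let $\mathbb P$ be the sum of the indecomposable projectives of $\hat\cC$. We obtain an isomorphism of $R$-algebras
\[
\End(\mathbb P)\cong E\otimes_SR.
\]
Hence $\hat\cC$ is the category of finitely generated right modules over this ring, and $\cC\simeq\nil E$. Since $E$ is free over $S$, forgetting equivariance identifies $E/S_+E$ with $\bar E$. Therefore $\cC_0\simeq\rmod\bar E$.
\end{proof}

\subsection{Three lemmas on extensions}
\begin{lem}\label{l:real}
The functor $D^b(\cC_0)\to D^b_{H,\psi}(\B)$ is an equivalence. In particular $A\cong\Ext^\bullet_{\bar E}(\bar E_0,\bar E_0)$, where $\bar E_0$ is the component of degree zero.
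\end{lem}

\begin{proof}
In the equivariant derived category, the complex of Lemma \ref{l:flat} modulo $\fm$ represents the functor $\mathcal M\mapsto R\Gamma(H,F^*\otimes R\Gamma(\B,\mathcal M))$; see \cite{BL2}. By that lemma, the complex is isomorphic to $P_F/\fm P_F$. By (T1) and \eqref{e:skr}, these projective generators of $\cC_0$ have no higher extensions with objects of $\cC_0$ in the equivariant derived category. This implies the assertion.
\end{proof}

\begin{lem}\label{l:formal}
The differential graded algebras that compute $E$ and $\bar E$ are formal.
\end{lem}

\begin{proof}
Pass to $\ell$-adic sheaves over a finite field of large characteristic \cite[\S6]{BBD}, and normalize the $IC_\sigma$ to have weight zero. By Lemma \ref{l:ff}, the algebra $E$ acts faithfully on $\Hom^\bullet(\delta_{c_0},\LL)$, compatibly with Frobenius. By contraction to the origin, the component of degree $i$ of this module is pure of weight $i$. Hence the same holds for $E$ and for its quotient $\bar E$. Purity implies formality by Deligne's argument; see \cite[Appendices A and B]{PV}.
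\end{proof}

Let $I$ be the injective hull of $\LL$ in the category of $\W$-modules that are unions of objects of $\check\cC$. It is an increasing union of objects $I_k\in\check\cC$. The next lemma is a monodromic variant of \cite[\S3.3]{BGS}.

\begin{lem}\label{l:inj}
We have $\Ext^i_\W(\F,I)=0$ for all $\F\in\check\cC$ and $i>0$.
\end{lem}

\begin{proof}
The case $i=1$ holds because $\check\cC$ is closed under extensions. Each orbit $j_\sigma:\sigma\to N$ is the product of an affine space and a torus. So $j_{\sigma!}$ and $j_{\sigma*}$ are exact, and $\Delta_\sigma=j_{\sigma!}\mathcal O_\sigma$ lies in $\check\cC$. The cohomology modules of $j_\sigma^!I$ are unions of unipotent local systems. These are the torsion modules over a power series ring, and their extensions may be computed over that ring.

We claim that $j_\sigma^!I$ is an injective such module, placed in degree zero. Order the orbits so that initial unions are open in $\I$, and argue by induction. Remove the orbits after $\sigma$, and let $j$ be the inclusion of the complement of $\sigma$. By induction, $j_*j^*I$ is a successive extension of modules $j_{\tau*}j_\tau^!I$, so it lies in degree zero. Hence $j_\sigma^!I$ has only two cohomology modules, $Y^0$ and $Y^1$. There is an exact sequence
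\[
0\to\Ext^1(\mathcal O_\sigma,Y^0)\to\Ext^1_\W(\Delta_\sigma,I)\to\Hom(\mathcal O_\sigma,Y^1)\to\Ext^2(\mathcal O_\sigma,Y^0).
\]
The second term is zero. So $Y^0$ is injective, the last term vanishes, and $Y^1=0$. This proves the claim.

The claim gives $\Ext^i_\W(\Delta_\sigma,I)=0$ for all $i>0$. The kernel of the surjection $\Delta_\sigma\to IC_\sigma$ lies in $\check\cC$. The lemma now follows by induction on $i$, using the long exact sequence.
\end{proof}

\subsection{The second equivalence}
\begin{proof}[Proof of Theorem \ref{t:main}(2) and (3)]
The module $\LL$ is a compact object of the derived category of $\W$. By Lemma \ref{l:formal} and derived Morita theory \cite{Ke}, the functor $\RHom_\W(\LL,-)$ identifies the localizing subcategory generated by $\LL$ with the derived category of differential graded modules over $(\bar E,0)$. This subcategory contains $I$.

By Lemma \ref{l:inj}, the image of $I$ has cohomology $\bar E_0$, in degree zero. The higher operations of a minimal $A_\infty$-model of this image would raise degrees, so they vanish. Hence the image is the module $\bar E_0$. Lemma \ref{l:inj} also gives
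\[
\RHom_\W(I,I)=R\varprojlim\Hom(I_k,I)=\End(I),
\]
since the transition maps are surjective. So $\RHom_{(\bar E,0)}(\bar E_0,\bar E_0)$ has cohomology only in degree zero, where it is $\End(I)$.

On the other hand, its cohomology in degree $d$ is the product over $i$ of the components of internal degree $d-i$ of $\Ext^i_{\bar E}(\bar E_0,\bar E_0)$. Thus each $\Ext^i$ is concentrated in internal degree $-i$, which means that $\bar E$ is Koszul. By Lemma \ref{l:real}, its Koszul dual is $A$. This algebra is Koszul as well \cite[\S2.10]{BGS}, and (3) is proved.

The same computation gives $\End(I)\cong\prod_iA^i$. The functor $\F\mapsto\Hom(\F,I)^*$ identifies $\check\cC$ with the finite dimensional right modules over this complete algebra. This proves (2).
\end{proof}

\subsection{Consequences}
Let $D^b_{\mathrm{mon}}(\B)$ and $D^b_{\mathrm{mon}}(\W)$ be the unipotently monodromic derived categories on the two sides. They are generated by $\mathbb L$ and $\LL$. Let $\Perf$ denote perfect differential graded modules over an algebra with zero differential.

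\begin{cor}\label{c:derived}
There are equivalences of triangulated categories
\begin{align*}
D^b_{H,\psi}(\B)&\simeq D^b(\rmod\bar E),& D^b_{\mathrm{mon}}(\W)&\simeq\Perf(\bar E),\\
D^b_{\mathrm{mon}}(\B)&\simeq D^b(\nil E),& D^b_{\check B}(\W)&\simeq\Perf(E).
\end{align*}
\end{cor}

\begin{proof}
The right column follows from Lemma \ref{l:formal}, and the upper left entry is Lemma \ref{l:real}. The proof of that lemma also applies with coefficients in $R$. It identifies $D^b_{\mathrm{mon}}(\B)$ with the complexes in $D^b(\hat\cC)$ whose cohomology lies in $\cC$. By the Artin--Rees lemma, these form $D^b(\cC)$.
\end{proof}

In each row, complexes of graded modules provide a common graded version of the two categories, with the usual difference in finiteness conditions. On the left one forgets the internal grading. On the right one adds it to the cohomological grading.

Write $L_\sigma$ for the simple object of $\cC_0$ that corresponds to $IC_\sigma$. The standard properties of Koszul algebras \cite[\S\S2.4, 2.11]{BGS} give the following.

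\begin{cor}\label{c:num}
The multiplicity of $L_\tau$ in the $i$-th radical layer of the projective cover of $L_\sigma$ in $\cC_0$ is $\dim\Ext^i_\W(IC_\tau,IC_\sigma)$. The two $p\times p$ matrices with entries
\[
\sum_i\dim\Ext^i_{H,\psi}(L_\sigma,L_\tau)\,v^i\qquad\text{and}\qquad\sum_i\dim\Ext^i_\W(IC_\sigma,IC_\tau)\,(-v)^i
\]
are inverse to each other.
\end{cor}

Here we use that both matrices are symmetric, by Verdier duality on $\I$.

\section{Examples}\label{s:ex}

\begin{exam}
Let $G_n=SO(3)$ and $m=2$. The torus $B_2$ has three orbits on $\B_3=\mathbb P^1$. On the dual side $\I=\C^2$, and the orbit closures are $0\subset\ell\subset\C^2$ for a line $\ell$. The line corresponds to the open orbit on $\mathbb P^1$, and the other two correspond to the fixed points.

Both $\bar E$ and $A$ are quotients of the path algebra of the quiver $\bullet\rightleftarrows\bullet\rightleftarrows\bullet$. In $\bar E$, all cycles of length two vanish. In $A$, the two paths of length two between the end vertices vanish. The matrices of Corollary \ref{c:num} are
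\[
\frac1{1-v^2}\begin{pmatrix}1&v&0\\v&1+v^2&v\\0&v&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&-v&v^2\\-v&1&-v\\v^2&-v&1\end{pmatrix}.
\]
\end{exam}

\begin{exam}
Let $G_n=SO(4)$ and $m=3$. Then $\I$ is the quadric cone of pairs of proportional vectors in $V=\C^2$. Let $\ell\subset V$ be the line fixed by $\sB$. The five $B_3$-orbits on $\B_4$ are labelled in \cite[Example 7.2]{CE2} by flags in standard form.

The functor $\theta_s$ doubles the projective cover of a simple module exactly when it does not kill that module. For the module attached to an orbit, this means that the orbit is raised by $s$ in the extended monoid action of \emph{loc.\ cit.} On the dual side, $\theta_s$ doubles $IC_\sigma$ exactly when $IC_\sigma$ lies in the image of $\pi_s^*$. These conditions determine the bijection:
\[
\begin{array}{c|ccccc}
\text{orbit on }\B_4&(e_1)&(e_2)&(e_{-2})&(e_{-1})&(\hat e_1)\\ \hline
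\text{orbit closure in }\I&\I&0\times V&0&\ell\times\ell&0\times\ell
\end{array}
\]
The four linear subspaces are the $N_c$. The intersection complex of the cone is obtained from them only by wall-crossing. The bijection neither preserves nor reverses the closure order.
\end{exam}

\begin{thebibliography}{BZSV}
\bibitem[AJS]{AJS} H. H. Andersen, J. C. Jantzen and W. Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16, Part 1 (1993), 1--50.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BGi]{BGi} A. Beilinson and V. Ginzburg, \emph{Wall-crossing functors and $\D$-modules}, Represent. Theory 3 (1999), 1--31.
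\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996), 473--527.
\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BGe]{BGe} J. Bernstein and S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980), 245--285.
\bibitem[BL1]{BL} J. Bernstein and V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.
\bibitem[BL2]{BL2} J. Bernstein and V. Lunts, \emph{Localization for derived categories of $(\fg,K)$-modules}, J. Amer. Math. Soc. 8 (1995), 819--856.
\bibitem[BV]{BV} R. Bezrukavnikov and K. Vilonen, \emph{Koszul duality for quasi-split real groups}, Invent. Math. 226 (2021), 139--193.
\bibitem[BY]{BY} R. Bezrukavnikov and Z. Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013), 1--98.
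\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003), 209--216.
\bibitem[BFT]{BFT} A. Braverman, M. Finkelberg and R. Travkin, \emph{Relative Langlands duality and Koszul duality}, arXiv:2604.14085.
\bibitem[BGo]{BGo} J. Brundan and S. Goodwin, \emph{Good grading polytopes}, Proc. London Math. Soc. 94 (2007), 155--180.
\bibitem[CE1]{CE1} M. Colarusso and S. Evens, \emph{$B_{n-1}$-bundles on the flag variety, I}, J. Algebra (2022).
\bibitem[CE2]{CE2} M. Colarusso and S. Evens, \emph{$B_{n-1}$-bundles on the flag variety, II}, J. Algebra (2023).
\bibitem[FGT]{FGT} M. Finkelberg, V. Ginzburg and R. Travkin, \emph{Lagrangian subvarieties of hyperspherical varieties}, Geom. Funct. Anal. 35 (2025).
\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002), no.~5, 243--255.
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012), 1--109.
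\bibitem[Ke]{Ke} B. Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 63--102.
\bibitem[PV]{PV} A. Polishchuk and M. Van den Bergh, \emph{Semiorthogonal decompositions of the categories of equivariant coherent sheaves for some reflection groups}, J. Eur. Math. Soc. 21 (2019), 2653--2749.
\bibitem[Sa]{Sa} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. 135 (2013), 1291--1381.
\bibitem[So]{So} W. Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990), 421--445.
\bibitem[We]{We} B. Webster, \emph{Gelfand--Tsetlin modules in the Coulomb context}, arXiv:1904.05415.
\end{thebibliography}

\end{document}
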